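\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\SL}{\mathcal{S}_\Lambda}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Smooth Structure of the Singular Set of Stationary Solutions to the Liouville Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u$ be a stationary weak solution to $-\Delta u=e^u$ in an open subset of $\R^n$, $n\ge3$. We prove that, outside a set of Hausdorff dimension at most $n-4$, the singular set of $u$ is locally contained in a $C^\infty$ submanifold $\M$ of dimension $n-3$. At these points the blow-up is unique, and $u$ is asymptotic to $\log(2/\dist(\cdot,\M)^2)$. Neither stability nor a Morrey bound is assumed.
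\end{abstract}

{\noindent\small{\bf MSC 2020.} 35J61, 35B44, 35B65, 35A21.}

\tableofcontents

\section{Introduction and main results}

We study the singularities of weak solutions to
\begin{equation}\label{eq}
-\Delta u=e^u\quad\text{in }\Omega,
\end{equation}
where $\Omega\subseteq\R^n$ is open. By a weak solution we mean a distributional solution with $u\in H^1_{loc}$ and $e^u\in L^1_{loc}$. Its singular set $\Sigma=\Sigma(u)$ is the complement of the largest open set on which $u$ is smooth.

For $n=2$ the set $\Sigma$ is empty, by the work of Brezis and Merle \cite{BM}. For $n\ge3$ the equation is supercritical, and one considers \emph{stationary} solutions. These are the weak solutions which are also critical for $\int(\frac12|\nabla u|^2-e^u)$ under variations of the domain, that is,
\[
\dv S(u)=0,\qquad S(u):=\nabla u\otimes\nabla u-\Big(\frac12|\nabla u|^2-e^u\Big)\mathrm{Id}.
\]
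Writing $x=(y,z)\in\R^3\times\R^{n-3}$, $r=|y|$ and $\theta=y/r$, the basic singular example is
\[
U(x):=\log\frac{2}{r^2}.
\]
We call $\{r=0\}$ the axis. The class of stationary solutions is preserved by the rescalings $u_{x,s}:=u(x+s\,\cdot)+2\log s$.

Da Lio \cite{DaLio} proved that $\Sigma$ has dimension at most $1$ when $n=3$. Da Lio and Hyder refined this as follows.

\begin{thmx}[Theorems 1.2 and 1.4, \cite{DH}]\label{thmA}
Let $n=3$ and let $u$ be stationary. Then $\mathcal H^1(\Sigma)=0$. If moreover $s^{-1}\int_{B_s(x)}|\nabla u|^2$ is bounded over all balls in $\Omega$, then $\Sigma$ is discrete, and for $x\in\Sigma$ the functions $u_{x,s}$ converge as $s\to0$ to $U+2\varphi(\theta)$, where $-\Delta_{S^2}\varphi+1=e^{2\varphi}$.
\end{thmx}

Such asymptotics had been obtained under a pointwise bound by Bidaut-V\'eron and V\'eron \cite{BV}. The extension to $n>3$, asked for in \cite{DH}, was carried out by Fu, Wang, Wang and Wu \cite{FWWW}. They prove small energy regularity and $\mathcal H^{n-2}(\Sigma)=0$ in every dimension. In their blow-up analysis, which works with local Morrey bounds, they also obtain homogeneous blow-ups and $\dim\Sigma\le n-3$. For power nonlinearities, rectifiability of the singular strata is studied in \cite{FWZ}.

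Our aim is to pass from the size of $\Sigma$ to its differentiable structure. Let $\Sigma^*$ be the set of $x\in\Sigma$ such that, along \emph{some} sequence $s\to0$, $u_{x,s}$ converges in $L^2_{loc}$ to a rotation of $U$.

\begin{thm}\label{main}
Let $n\ge3$ and let $u$ be a stationary solution to \eqref{eq}.
\begin{itemize}
\item[(i)] The set $\Sigma\setminus\Sigma^*$ is empty if $n=3$, countable if $n=4$, and of Hausdorff dimension at most $n-4$ if $n\ge5$.
\item[(ii)] For every $x_0\in\Sigma^*$ there are a ball $B$ centered at $x_0$ and an embedded $C^\infty$ submanifold $\M$ of dimension $n-3$ such that $\Sigma^*\cap B$ is closed in $B$ and contained in $\M$. For $x\in\Sigma^*\cap B$ and small $s$,
\[
\Big\|u_{x,s}-\log\frac{2}{\dist(\cdot,T_x\M)^2}\Big\|_{L^2(B_1)}\le Cs.
\]
\item[(iii)] For every $k\in\mathbb N$ there are $C_k,s_k>0$ such that each $x\in B$ with $\dist(x,\Sigma^*)\le s_k$ and $\dist(x,\M)>\dist(x,\Sigma^*)^k$ is a regular point, and
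\[
\Big|u(x)-\log\frac{2}{\dist(x,\M)^2}\Big|\le C_k\dist(x,\M).
\]
\end{itemize}
\end{thm}

The dimensions are optimal, as shown by $U$ and by $\log(4/(x_1^2+\dots+x_4^2))$. By (iii), the exceptional points also approach $\M$ to infinite order near $\Sigma^*$. In dimension three, the Morrey hypothesis in Theorem \ref{thmA} can be dropped, only $\varphi=0$ occurs, and there is an explicit rate.

\begin{cor}\label{cor3}
If $n=3$ and $u$ is stationary, then $\Sigma$ is discrete, and near each $x_0\in\Sigma$
\[
u(x)=\log\frac{2}{|x-x_0|^2}+O\big(|x-x_0|^{(\sqrt{17}-1)/2}\big).
\]
\end{cor}

The same description applies to the concentration set in the compactness theorem \cite[Theorem 1.3]{DH}, in all dimensions.

\begin{cor}\label{corseq}
Let $\Omega$ be connected and let $u_k$ be stationary solutions with $\int_\Omega(|\nabla u_k|^2+e^{u_k})\le C$. Up to a subsequence, either $u_k\to-\infty$ locally uniformly, or $u_k$ converges to a stationary solution $u$ in $H^1_{loc}(\Omega)$ and in $C^2_{loc}(\Omega\setminus\Sigma(u))$. In the second case the concentration set is $\Sigma(u)$, and it satisfies (i)--(iii).
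\end{cor}

The proof follows the blow-up scheme of Simon \cite{Simon} for cylindrical tangent cones, from which we take the use of the vector field $y$ together with the monotonicity formula. His uniqueness theorem assumes that points of high density leave no holes along the axis. Sz\'ekelyhidi \cite{Sz} replaces this assumption, for certain minimizing cones, by a non-concentration estimate based on barriers; see also \cite{FH} for recent work on tangent flows. Here nothing prevents holes a priori, since $U$ is a limit of smooth solutions, and $U$ is unstable. We obtain non-concentration from a Liouville theorem in $\R^3$. We then make use of the instability: a Jacobi field which is radial in $y$ oscillates at the axis and carries a positive flux, and this is incompatible with the monotonicity formula. All the remaining Jacobi fields come from approximate solutions with a smooth singular set, which gives expansions of every order. As in \cite{FZ,BDF}, Whitney's theorem then produces $\M$.

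Two questions are left open. We do not prove that $\Sigma^*$ is open in $\M$, which would make $\Sigma^*$ itself a manifold. Nor do we prove uniqueness of the blow-up on $\Sigma\setminus\Sigma^*$.

\section{Monotonicity formula and compactness}\label{sec2}

This section provides the Morrey bound and the compactness used later. It overlaps in part with \cite{DH,FWWW}; we give proofs because we need the statements without additional hypotheses.

Let $\sigma=|S^{n-1}|$, let $\bar u(x,s)$ be the mean of $u$ on $\partial B_s(x)$, and set
\[
D=s^{2-n}\int_{B_s(x)}|\nabla u|^2,\qquad V=s^{2-n}\int_{B_s(x)}e^u,\qquad m=\bar u(x,s)+2\log s,
\]
and $\E(x,s)=\frac12D-V+2\sigma m$. The equation and the Pohozaev identity give
\begin{equation}\label{mono}
s\partial_sm=2-\frac V\sigma,\qquad s\partial_s\E=\int_{\partial B_1}(\partial_\nu u_{x,s}+2)^2
\end{equation}
(see \cite[Proposition 4.1]{DH}; the computation is the same for every $n$). By the Cauchy--Schwarz inequality,
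\begin{equation}\label{CS}
\sigma|m(x,t)-m(x,s)|^2\le\log(t/s)\,\big(\E(x,t)-\E(x,s)\big),\qquad s<t.
\end{equation}
Superharmonicity and Jensen's inequality give $m\le\log(V/|B_1|)$, so $\E\le C(1+D+V)$. Testing \eqref{eq} with $u^+$ times a cutoff gives
\begin{equation}\label{LlogL}
\int_{B_1}u^+e^u\le C\int_{B_2}(|\nabla u|^2+e^u).
\end{equation}
We write $m^-=\max\{-m,0\}$.

\begin{lem}\label{epsreg}
Let $u$ be stationary in $B_8$, with $\E(x,4)\le E_0$ for $x\in B_2$. There are $C$ and $m_0$, depending on $n$ and $E_0$, such that $(D+V)(0,1)\le C(1+m^-(0,1))$, and such that $m(0,1)\le-m_0$ implies $u\le0$ in $B_{1/2}$.
\end{lem}

\begin{proof}
{\bf 1.} Let $x\in B_1$, $s\le2$ and $\delta=E_0-\E(x,s)\ge0$. Integrating the first identity in \eqref{mono} over $[s,2s]$ and using \eqref{CS}, we get $V(x,s)\le C(1+\sqrt\delta)$. Since $\frac12D+\delta=E_0+V-2\sigma m$, it follows that
\begin{equation}\label{Dm}
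D+V+\delta\le C(1+m^-).
\end{equation}

{\bf 2.} Suppose that $a:=-m(0,1)$ is large. By \eqref{CS} and \eqref{Dm}, $(D+V)(0,2)\le Ca$. The Poincar\'e and trace inequalities then give $m(x,1)\le-a/2$ for $x\in B_1$. If $m(x,s)=-\sqrt a$ for some $s<1$, then \eqref{CS} and \eqref{Dm} give $a^2\le C\sqrt a\log(1/s)$. Hence $m(x,s)\le-\sqrt a$ for $e^{-T}\le s\le1$, where $T=ca^{3/2}$. Moreover, for $s\le1$,
\begin{equation}\label{cheb}
|\{x\in B_1:u(x)\ge\bar u(x,s)+1\}|\le\int_{B_1}|u-\bar u(\cdot,s)|^2\le Cas^2.
\end{equation}
Taking $s=e^{-j}$ with $0\le j\le T$, we see that the layer $\{1\le u-2j+\sqrt a\le3\}$ contributes at most $Cae^{-\sqrt a}$ to $\int_{B_1}e^u$. So does $\{u\le1-\sqrt a\}$. On the rest of $B_1$ we have $u\ge T$, and \eqref{LlogL} applies. Thus
\[
V(0,1)\le CTae^{-\sqrt a}+Ca/T\le Ca^{-1/2}.
\]

{\bf 3.} Only centers in $B_1$ have been used, so Step 2 applies to $u_{x,s}$ for $x\in B_1$ and $s\le1$. For large $a$ it shows that $V(x,s)\le\sigma/n$ whenever $m(x,s)\le-a/2$. By \eqref{mono} the latter inequality persists as $s$ decreases from $1$, and $\bar u(x,s)\le-\frac a2+\frac1n\log\frac1s$. Now \eqref{cheb} gives $|B_1\cap\{u\ge t+1-a/2\}|\le Cae^{-2nt}$ for $t\ge0$, whence $\int_{B_1}e^{nu}\le1$. Therefore $u(x)\le\bar u(x,\frac12)+C\le0$ in $B_{1/2}$.
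\end{proof}

Let $\SL(\Omega)$ be the class of stationary solutions with $D+V\le\Lambda$ on all balls in $\Omega$. Lemma \ref{epsreg} applies to their rescalings with $E_0=E_0(n,\Lambda)$.

\begin{prop}\label{comp}
\emph{(a)} If $u$ is stationary, $\int_\Omega(|\nabla u|^2+e^u)\le C_0$ and $\Omega'\Subset\Omega$, then $u\in\SL(\Omega')$ with $\Lambda=\Lambda(C_0,\Omega',\Omega)$.

\emph{(b)} Let $\Omega$ be connected and $u_k\in\SL(\Omega)$. Up to a subsequence, either $u_k\to-\infty$ locally uniformly, or $u_k\to u\in\SL(\Omega)$ in $H^1_{loc}(\Omega)$ and in $C^2_{loc}(\Omega\setminus\Sigma(u))$, with $e^{u_k}\to e^u$ in $L^1_{loc}$ and $\mathcal H^{n-2}(\Sigma(u))=0$.
\end{prop}

\begin{proof}
(a) Fix $0<\rho<\dist(\Omega',\partial\Omega)/8$. By monotonicity, Lemma \ref{epsreg} applies uniformly to $u_{x,s}$ for $x\in\Omega'$ and $s\le\rho$. Let $t$ be the least radius in $[s,\rho]$ with $m(x,t)\ge-m_0$, or $t=\rho$ if there is none. Then $(D+V)(x,t)\le C$. If $t>s$, then also $u_{x,t}\le0$ in $B_{1/2}$, so $|\nabla u_{x,t}|\le C$ in $B_{1/4}$. In both cases $(D+V)(x,s)\le C$.

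(b) If the means of $u_k$ on some ball tend to $-\infty$, the first alternative follows from Poincar\'e's inequality, Lemma \ref{epsreg} and elliptic estimates. Otherwise we may assume that $u_k\rightharpoonup u$ in $H^1_{loc}$, and $e^{u_k}\to e^u$ in $L^1_{loc}$ by \eqref{LlogL}. Spherical means converge too. If $\liminf_{s\to0}m(x,s)=-\infty$ for $u$, Lemma \ref{epsreg} gives $C^2$ convergence near $x$. The other points form $\Sigma(u)$, and there $\limsup_{s\to0}V(x,s)\ge2\sigma$ by the first identity in \eqref{mono}. As $e^u\in L^1_{loc}$, this gives $\mathcal H^{n-2}(\Sigma(u))=0$. As in \cite[Corollary 1.5]{DH}, we cover a compact part of $\Sigma(u)$ by balls with $\sum s_i^{n-2}<\ve$. They carry energy at most $\Lambda\ve$, so the convergence is strong and $u$ is stationary.
\end{proof}

The density $\Theta(u,x):=\lim_{s\to0}\E(x,s)$ is upper semicontinuous in $(u,x)$ for this convergence. It equals $-\infty$ at regular points. At a singular point $-m_0\le m(x,s)\le C$ for small $s$, so the density is finite and $u_{x,s}$ subconverges as $s\to0$. We call the limits $u_0$ \emph{tangents}. They satisfy $\E(0,\cdot)\equiv\Theta(u,x)$, and by \eqref{mono} they are homogeneous: $(u_0)_{0,s}=u_0$.

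Finally, put
\[
\Theta_0=\Theta(U,0),\qquad F(t)=e^t-1-t,\qquad\mathcal L(\phi)=\frac12|\nabla\phi|^2-\frac2{r^2}F(\phi).
\]
An integration by parts gives, for any solution $u$,
\begin{equation}\label{rel}
\E(0,s)-\Theta_0=s^{2-n}\int_{B_s}\mathcal L(u-U).
\end{equation}

\section{The decay estimate}

\subsection{Approximate solutions}

The linearized operator at $U$ is $L=\Delta+2/r^2$. If $Y_\ell$ is a spherical harmonic of degree $\ell$ on $S^2$, then $L(r^\gamma Y_\ell)=0$ exactly when $\gamma(\gamma+1)=\ell(\ell+1)-2$. The roots are
\begin{equation}\label{roots}
-\tfrac12\pm\tfrac{\sqrt7}2i\quad(\ell=0),\qquad 0,\,-1\quad(\ell=1),\qquad\gamma_\ell,\,-1-\gamma_\ell\quad(\ell\ge2),
\end{equation}
where $\gamma_\ell\ge\gamma_2=(\sqrt{17}-1)/2$. Put $\gamma_1=-1$. A \emph{regular field} of degree $\kappa$ is a $\kappa$-homogeneous solution of $L\psi=0$ which is a finite sum of terms $r^{\gamma_\ell}Y_\ell(\theta)P(r^2,z)$, with $\ell\ge1$ and $P$ a polynomial. The degrees form a discrete subset of $\{-1,0\}\cup[1,\infty)$. The fields of degree $0$ are the functions $-Ax\cdot\nabla U$ with $A$ skew-symmetric.

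Fix $K>2$ which is not a degree, and an integer $M\ge2K+1$. Let $\mathcal J$ be the span of the regular fields with degree in $(0,K)$. Choose a basis of homogeneous fields $J_i$, of degrees $\kappa_i$, and write $\xi=\sum\xi_iJ_i$ and $|\xi|=\max|\xi_i|$.

Let $\PP$ be the span of the functions $z^\alpha r^\gamma(\log r)^jY_\ell(\theta)$ with either $\gamma>1$, $j\ge0$, or $\gamma=1$, $j=0$. We give such a function the degree $|\alpha|+\gamma$. The space $\PP$ is closed under products. Moreover $r^2L$ maps $\PP$ onto itself, preserving degrees. Indeed, $r^2\Delta_y+2$ acts as an ordinary differential operator with constant coefficients in $\log r$, and no logarithm is needed to invert it when $\gamma=1$, since $1$ is not among the roots \eqref{roots}. The term $r^2\Delta_z$ is handled by induction on $|\alpha|$.

Each $\xi\in\mathcal J$ has the form $\xi=-p_\xi(z)\cdot\nabla_yU+h^1_\xi$. Here $h^1_\xi\in\PP$ has no logarithms, and $p=p_\xi$ is an $\R^3$-valued polynomial vanishing to second order at $0$. We use normal coordinates around the graph of $p$:
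\[
\Phi_\xi(y,z)=(p(z),z)+\binom{\mathrm{Id}}{-dp^T}(\mathrm{Id}+dp\,dp^T)^{-1/2}y .
\]
The Euclidean metric pulls back to $g=dy^2+g_0(z)+O(r)$, where $g_0=\mathrm{Id}+dp^Tdp$. Its Taylor coefficients in $\xi$ are polynomials in $x$. Since $\Delta_yU+e^U=0$, those of $\Delta_gU+e^U$ lie in $r^{-2}\PP$.

We choose $h_\xi=h^1_\xi+\dots+h^{2M}_\xi$, with $h^j_\xi\in\PP$ a homogeneous polynomial of degree $j$ in $\xi$, so that
\[
f_\xi:=\Delta_g(U+h_\xi)+e^{U+h_\xi}
\]
vanishes to order $2M$ at $\xi=0$. This is possible because the first order term of $f_\xi$ is $L\xi=0$, and the term of order $j\ge2$ is $Lh^j_\xi$ plus an element of $r^{-2}\PP$ which is already known. By induction, the coefficient of $\xi_{i_1}\cdots\xi_{i_j}$ in $h_\xi$ can be taken of degree $\kappa_{i_1}+\dots+\kappa_{i_j}\ge j$.

Set $\Phi^s=s^{-1}\Phi_\xi(s\,\cdot)=\Phi_{\xi(s\cdot)}$, $h^s=h_\xi(s\,\cdot)$ and $f^s=s^2f_\xi(s\,\cdot)$. For $|\xi|\le2$ and $s\le s_0$ small, we have on $B_8$
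\begin{equation}\label{model}
\|\Phi^s-\mathrm{id}\|_{C^4}\le Cs,\qquad|\nabla_y^i\nabla_z^jh^s|\le Csr^{1-i}\ \ (i+j\le2),\qquad|f^s|\le\frac{Cs^M}r.
\end{equation}
For the last bound, replace $\xi$ by $\tau\xi$. Then $rf^s$ is holomorphic and uniformly bounded for $|\tau|\le s^{-1/2}$, and the Schwarz lemma applies.

Given a solution $u$, we put
\[
\phi=u\circ\Phi_\xi-U-h_\xi,\qquad\phi_s=\phi(s\,\cdot),\qquad d(u,\xi,s)=\|\phi_s\|_{L^2(B_1)}.
\]
A subscript $s$ or $t$ denotes this dilation for other functions as well. Theorem \ref{main} rests on the following estimate.

\begin{thm}\label{decay}
There are $\lambda,s_1\in(0,\frac12)$ and $C$, depending on $n,\Lambda,K$, with the following property. Let
\begin{equation}\label{hyp}
u\in\SL(B_1),\qquad\Theta(u,0)\ge\Theta_0,\qquad|\xi|\le1 .
\end{equation}
If $s\le s_1$ and $d(u,\xi,s)\le s^K$, then there are a rotation $O$ and $\xi'\in\mathcal J$ with
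\[
|O-\mathrm{Id}|\le Cs^K,\qquad|\xi_i'-\xi_i|\le Cs^{K-\kappa_i},\qquad d(u\circ O,\xi',\lambda s)\le(\lambda s)^K.
\]
\end{thm}

We first establish some estimates, assuming \eqref{hyp} and $s\le s_0$ throughout. Two rigidity statements, Lemmas \ref{rigid} and \ref{linear}, are proved independently in Section \ref{sec5}.

With $v=U+h^s$, and $g$ the metric induced by $\Phi^s$, we have
\begin{equation}\label{eqphi}
-\Delta_g\phi_s=e^v(e^{\phi_s}-1)+f^s .
\end{equation}
The origin is singular, so the means of $u_{0,s}$ are bounded. Together with Hardy's inequality this gives
\begin{equation}\label{apriori}
\int_{B_8}\Big(|\nabla\phi_s|^2+\frac{\phi_s^2+F(\phi_s)}{r^2}\Big)\le C.
\end{equation}
We shall use the quantities
\[
Q(s)=s^{2K}+\int_{B_1}(\phi_s^2+|\nabla_z\phi_s|^2),\qquad Q^*(s)=\sup_{t\le s}\,(t/s)^{1/4}Q(t)\le C.
\]

\subsection{Non-concentration near the axis}

\begin{lem}\label{interior}
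Let $x\in B_6$ lie off the axis, $B=B_{r(x)/8}(x)$ and $a^2=s^{2M}+\fint_{2B}\phi_s^2$. Then
\[
\fint_B\big(r^2|\nabla\phi_s|^2+F(\phi_s)\big)\le Ca^2.
\]
There is $\ve_0>0$ such that, if $a\le\ve_0$, then $\phi_s$ is smooth in $B$ and its scale-invariant $C^{1,1/2}(B)$ norm is at most $Ca$.
\end{lem}

\begin{proof}
Let $a$ be small. On balls whose radius is a small fixed multiple of $r(x)$, the solution $u_{0,s}$ has $m\le-m_0$, because spherical means are bounded by solid means. By Lemma \ref{epsreg}, $\phi_s\le C$ on $\frac32B$. There \eqref{eqphi} is a linear equation with potential $O(r^{-2})$, and both claims follow from elliptic estimates. If $a\ge\ve_0$, the first claim follows from the Morrey bound and $F(t)\le e^t+|t|$.
\end{proof}

\begin{prop}\label{hardy}
With $\mu=1/(2M)$,
\[
\int_{B_1}r^{\mu-1}\big(\phi_s^2+r^2|\nabla\phi_s|^2+F(\phi_s)\big)\le CQ(2s).
\]
\end{prop}

\begin{proof}
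Let $\beta=2+\mu$, choose $2<\beta_1<\beta<\beta_2<3$, and put $w_j=\min\{2^{j\beta_1},2^{j\beta_2}\}$. Fix $\ve>0$ with $\ve\sum_{j\in\mathbb Z}w_j2^{-j\beta}\le\frac12$. Let $b(z,\rho)$ be the mean of $\phi_s^2$ on $\{(y,z'):\rho<r<2\rho,\ |z'-z|<\rho\}$.

{\bf Claim.} There is $N\ge4$ such that, for $|z|\le\frac32$ and $\rho\le4^{-N}$,
\[
b(z,\rho)\le\ve\max_{|j|\le N}w_jb(z,2^j\rho)+N\rho^{2-n}\int_{B_{2^N\rho}(0,z)}|\nabla_z\phi_s|^2+Ns^{2M}.
\]

Otherwise take counterexamples with $N\to\infty$, and set $b=b(z,\rho)$ and $\tilde\phi=\phi_s((0,z)+\rho\,\cdot)$. After this rescaling $h^s$ tends to $0$, and $f^s$ is $o(\sqrt b)$ locally off the axis. The coordinate maps subconverge to a linear map which sends the $y$-space isometrically onto the orthogonal complement of the image of the $z$-space. For every fixed $R$ and $j$,
\begin{equation}\label{contra}
\int_{B_R}|\nabla_z\tilde\phi|^2=o(b),\qquad b(z,2^j\rho)\le\frac b{\ve w_j}.
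\end{equation}
The Morrey bound and Poincar\'e's inequality give $\sqrt b\le\sqrt{b(z,2^j\rho)}+C_j$. Choosing $j$ with $\ve w_j\ge4$, we see that $b$ is bounded.

Suppose that $b$ has a positive limit. By Proposition \ref{comp}, $\tilde\phi$ subconverges in $L^2_{loc}$ to $u_\infty(y)-U\not\equiv0$, where $u_\infty$ is stationary in $\R^3$ and satisfies a Morrey bound. The mean of $(u_\infty-U)^2$ on $\{R<r<2R\}$ is $O(R^{-\beta_1})$ as $R\to\infty$. This contradicts Lemma \ref{rigid}.

Suppose that $b\to0$. By \eqref{contra} and Poincar\'e's inequality in $z$, the functions $\tilde\phi/\sqrt b$ are bounded in $L^2_{loc}$ off the axis. By Lemma \ref{interior} they subconverge there to a solution $\psi(y)\not\equiv0$ of $L\psi=0$. The mean of $\psi^2$ on $\{R<r<2R\}$ is $O(R^{-\beta_1})$ at infinity and $O(R^{-\beta_2})$ at zero. The first bound excludes the roots in \eqref{roots} with real part at least $-1$. The second excludes the others, which are less than $-\frac52$. This proves the Claim.

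Multiply the Claim by $\rho^\beta$, integrate in $z$ and sum over dyadic $\rho\le4^{-N}$. The left side is finite by \eqref{apriori}. By the choice of $\ve$ it absorbs the first term on the right, up to finitely many scales which contribute $C\int_{B_2}\phi_s^2$. The gradient terms sum to at most $C\sum\rho^{\beta-1}\int_{B_2}|\nabla_z\phi_s|^2$. Hence $\int_{B_{5/4}}r^{\beta-3}\phi_s^2\le CQ(2s)$. Lemma \ref{interior} and a Whitney covering complete the proof.
\end{proof}

\subsection{Consequences of stationarity}

Let $\eta=(1-|x|^2)_+^4$ and $\varpi=8(1-|x|^2)_+^3$, so that $\nabla\eta=-\varpi x$ and $\varpi^2\le64\eta$. Define
\[
I(\psi)=\int\varpi\psi^2,\qquad R(\psi)=\int\varpi(x\cdot\nabla\psi)^2,
\]
\[
\B(\psi)=\int\varpi\Big[\frac{r^2}2|\nabla\psi|^2-\psi^2-(y\cdot\nabla\psi)(x\cdot\nabla\psi)\Big]-\int\eta|\nabla_z\psi|^2 .
\]
Let $\tilde\B$ be obtained from $\B$ by replacing the term $\psi^2$ with $2F(\psi)$.

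\begin{lem}\label{poho}
The function $W(s)=\int\eta\,\mathcal L(\phi_s)$ satisfies $\lim_{s\to0}W(s)\ge0$ and
\[
|sW'(s)-R(\phi_s)|+|W(s)-\tilde\B(\phi_s)|\le Cs^{1/2}Q(2s).
\]
\end{lem}

\begin{proof}
As $s\to0$, $\phi_s$ subconverges to $u_0-U$, where $u_0$ is a tangent. By Proposition \ref{comp} and \eqref{rel}, $W(s)$ tends to a positive multiple of $\Theta(u,0)-\Theta_0$.

Now fix $s$, drop it from the notation, and put $w=v+\phi$. Let $X$ be a $C^2$ vector field supported in $\bar B_1$ and tangent to the axis. Then $Xv$ is bounded and belongs to $H^1$, and $\dv(e^vX)=O(r^{-2})$. With all operations taken in the metric $g$, set
\[
\mathcal A(a,b)=\int\langle\nabla_{\nabla a}X,\nabla b\rangle+\langle\nabla_{\nabla b}X,\nabla a\rangle-\langle\nabla a,\nabla b\rangle\dv X .
\]
Integrating by parts, we find $\frac12\mathcal A(v,v)=\int\langle\nabla v,\nabla(Xv)\rangle$ and
\[
\mathcal A(v,a)=\int\langle\nabla a,\nabla(Xv)\rangle-a\dv(e^vX)-fXa .
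\]
The second identity holds first for smooth $a$ vanishing near the axis, and then for all $a\in H^1$ by density and Hardy's inequality. With $a=1$ it gives $\int\dv(e^vX)=0$. Stationarity gives $\frac12\mathcal A(w,w)=-\int e^w\dv X$, and the equation gives $\int\langle\nabla w,\nabla(Xv)\rangle=\int e^wXv$. Combining these,
\begin{equation}\label{relstat}
\frac12\mathcal A(\phi,\phi)+\int F(\phi)\dv(e^vX)=\int fX\phi .
\end{equation}

Take $X=Z/\omega$, where $\omega(z)=\sqrt{\det g_0}$ and $Z$ is $\eta x$ or $\eta y$. Put $a^{ij}=g^{ij}\sqrt{\det g}/\omega$. In Euclidean notation the left side of \eqref{relstat} is
\[
\int(\partial_iZ^j-Z^j\partial_i\log\omega)a^{ik}\phi_k\phi_j-\frac12\dv(a^{ij}Z)\phi_i\phi_j+F(\phi)\dv\Big(\frac{\sqrt{\det g}}\omega e^vZ\Big).
\]
We have $(a^{ij})=\mathrm{Id}\oplus g_0^{-1}+O(sr)$ and $e^v\sqrt{\det g}/\omega=e^U(1+O(sr))$. The remainders keep their size when differentiated along $Z$. The terms involving $\nabla\omega$, or $g_0^{-1}-\mathrm{Id}$ and its derivatives, are bounded by $Cs|\nabla_z\phi|(|\nabla_z\phi|+r|\nabla\phi|)$. Therefore
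\begin{multline*}
\Big|\int\partial_iZ^j\phi_i\phi_j-\frac12|\nabla\phi|^2\dv Z+F(\phi)\dv(e^UZ)\Big|\\
\le Cs\int_{B_1}\Big(|\nabla_z\phi|^2+r|\nabla\phi|^2+\frac{F(\phi)}r\Big)+Cs^M .
\end{multline*}
We use \eqref{apriori} on $\{r<s^M\}$, and Proposition \ref{hardy} on the complement, where $r^{-\mu}\le s^{-1/2}$. This bounds the right side by $Cs^{1/2}Q(2s)$. The integral on the left equals $sW'-R$ for $Z=\eta x$, and $\tilde\B-W$ for $Z=\eta y$.
\end{proof}

Integrating from $0$, we obtain
\begin{equation}\label{key}
\int_0^{t'}R(\phi_\tau)\frac{d\tau}\tau\le\tilde\B(\phi_{t'})+Ct^{1/2}Q^*(2t)\qquad\text{for }0<t'\le t\le s_0/2 .
\end{equation}

\begin{lem}\label{Qbound}
There is $c\in(0,1)$ such that $d(u,\xi,s)\le s^K$ implies $Q^*(cs)\le Cs^{2K}$.
\end{lem}

\begin{proof}
By Lemma \ref{interior} and Young's inequality,
\[
\tilde\B(\phi_{t'})\le CI(\phi_{2t'})+Ct^{2K}-\frac12\int\eta|\nabla_z\phi_{t'}|^2,\qquad t'\le t.
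\]
Let $a=I(\phi_{2t})+t^{2K}+t^{1/2}Q^*(2t)$. Taking $t'=t$ in \eqref{key} gives $\int_0^tR(\phi_\tau)\,d\tau/\tau\le Ca$. Since $|\tau\partial_\tau\sqrt{I(\phi_\tau)}|\le\sqrt{R(\phi_\tau)}$, we deduce that $I(\phi_{2t'})\le Ca(1+\log(t/t'))$. By \eqref{key} the same bound holds for $\int\eta|\nabla_z\phi_{t'}|^2$. Hence
\[
Q^*(t/2)\le C\big(I(\phi_{2t})+t^{2K}+t^{1/2}Q^*(2t)\big).
\]
Apply this with $2t=s,s/4,\dots,4^{1-k}s$, where $k\ge4K$ is fixed. We get $Q^*(4^{-k}s)\le Cs^{2K}+Cs^{k/2}Q^*(s)\le Cs^{2K}$.
\end{proof}

\subsection{Proof of Theorem \ref{decay}}

Consider any sequence of data $(u,\xi,s)$ satisfying the hypotheses, with $s\to0$. It suffices to prove the conclusion along a subsequence, with $\lambda$ and $C$ independent of the sequence.

{\bf 1.} Put $t=cs/4$ and $\delta=t^K$. By Lemma \ref{Qbound}, $Q^*(4t)\le C\delta^2$. By Lemma \ref{interior}, $\phi_t/\delta$ subconverges in $C^1_{loc}(B_3\setminus\{r=0\})$ to a solution of $L\psi=0$. Moreover $\|\psi\|_{L^2(B_2)}\le C_1=C_1(n,\Lambda,K)$. By Proposition \ref{hardy}, $\phi_t/\delta$ and $r\nabla\phi_t/\delta$ converge strongly in $L^2(B_2)$, and $2F(\phi_t)/\delta^2\to\psi^2$ in $L^1(B_2)$. Also $\nabla_z\phi_t/\delta$ converges weakly in $L^2(B_2)$. By Fatou's lemma and lower semicontinuity, \eqref{key} yields
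\begin{equation}\label{lim1}
\int_0^\rho R(\psi_\tau)\frac{d\tau}\tau\le\B(\psi_\rho),\qquad0<\rho\le1 .
\end{equation}

{\bf 2.} Let $G(r,z)=r\int_{S^2}\psi(r\theta,z)\,\theta\,d\theta$. We show that
\begin{equation}\label{lim2}
\iint\nabla G^a\cdot\nabla\zeta\,dr\,dz=0,\qquad a=1,2,3,
\end{equation}
for every $\zeta=\zeta(r,z)\in C_c^\infty(B_2)$ which is independent of $r$ near the axis.

Test the stationarity of $w=v+\phi_t$ in the metric $g$ with $\zeta\partial_{y_a}$. The function $v$ satisfies the same identity up to $O(\int|f^t||\nabla v|)=O(t^M)$. Indeed, the boundary integrand on $\{r=\rho\}$ is $4\zeta\omega\theta_a/\rho^2+O(1/\rho)$, whose integral tends to $0$. Subtracting the two identities and using $\|g-\mathrm{Id}\|_{C^1}\le Ct$, we get
\[
\Big|\int(S(w)-S(v))e_a\cdot\nabla\zeta\Big|\le Ct\int_{B_2}\Big(|\nabla\phi_t|^2+\frac{|\nabla\phi_t|}r+\frac{|e^{\phi_t}-1|}{r^2}\Big)+Ct^M .
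\]
The part of the last integral over $\{r<\delta\}$ is $O(\delta)$, by the Morrey bound on $C\delta^{3-n}$ balls of radius $2\delta$. The rest is $O(\delta^{1-\mu})$, by Proposition \ref{hardy} and the Cauchy--Schwarz inequality. Since $K\mu<1$, the right side is $o(\delta)$. We also see that $\nabla w\to\nabla U$ in $L^2(B_2)$.

Near the axis the integrand on the left is $(\partial_aw\,\nabla_z\phi_t+\partial_a\phi_t\,\nabla_zh^t)\cdot\nabla_z\zeta$, and $|\nabla_zh^t|\le Ctr$. We can therefore divide by $\delta$ and pass to the limit:
\[
\int\frac1r\Big[\theta_a\nabla_z\psi\cdot\nabla_z\zeta+\Big(\partial_a\psi-\frac{\theta_a\psi}r\Big)\partial_r\zeta\Big]dx=0 .
\]
As $\int_{S^2}\partial_a\psi=(\partial_r+\frac2r)(G^a/r)$, this is \eqref{lim2}.

{\bf 3.} By Lemma \ref{linear}, in $B_1$ we have
\[
\psi=-Ax\cdot\nabla U+\hat\xi+\hat\psi,\qquad\|\hat\psi_\rho\|_{L^2(B_1)}\le C_1\rho^{K'}\quad(\rho\le1).
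\]
Here $A$ is skew-symmetric, $\hat\xi\in\mathcal J$, $|A|+|\hat\xi|\le CC_1$, and $K'$ is the least degree larger than $K$. Set $O=e^{\delta A}$ and $\xi_i'=\xi_i+t^{K-\kappa_i}\hat\xi_i$, and mark with a prime the objects associated with $(u\circ O,\xi')$. In $C^1$ we have
\[
\Psi:=(\Phi^t)^{-1}\circ O\circ\Phi'^{\,t}=\mathrm{id}+\delta\big(Ax+(p_{\hat\xi},-dp_{\hat\xi}^Ty)\big)+o(\delta).
\]
Also $h'^{\,t}-h^t=\delta h^1_{\hat\xi}+o(\delta)$, because each nonlinear term gains a factor $t$, up to logarithms. Now
\begin{equation}\label{change}
\phi_t'=\phi_t\circ\Psi+(U\circ\Psi-U)+(h^t\circ\Psi-h^t)+(h^t-h'^{\,t}).
\end{equation}
Since $U\in H^1_{loc}$ and $|\nabla h^t|\le Ct$, it follows that $\phi'_t/\delta\to\hat\psi$ in $L^2(B_1)$. Fix $\rho<1$ with $C_1\rho^{K'}\le\frac12\rho^K$. Then eventually $d(u\circ O,\xi',\rho t)\le(\rho t)^K$. This is the conclusion, with $\lambda=c\rho/4$. \hfill$\square$

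\section{Proof of Theorem \ref{main}}

\noindent{\bf Proof of (i).} If $u_0$ is a tangent, then $\E(x,s)\to\Theta(u_0,0)$ as $s\to\infty$, for every $x$. By \eqref{mono}, $\Theta(u_0,x)\le\Theta(u_0,0)$, with equality exactly when $u_0$ is invariant along $\R x$. Together with compactness and upper semicontinuity of the density, these are the hypotheses of the Almgren--White stratification theorem \cite{White}, applied to $e^\Theta$. It states that the singular points at which no tangent is invariant along a subspace of dimension $j+1$ form a set of dimension at most $j$, which is countable if $j=0$. By Lemma \ref{rigid}, a tangent which is invariant along a subspace of dimension $n-3$ is a rotation of $U$. This gives (i). \hfill$\square$

\medskip
\noindent{\bf Proof of (ii) and (iii).}
{\bf 1.} Fix $K$. Suppose that $u\in\SL(B_1)$, $\Theta(u,0)\ge\Theta_0$ and $d(u,0,s_1)\le s_1^K$. We iterate Theorem \ref{decay} at the radii $\lambda^js_1$, starting from $\xi=0$. The increments form geometric series, so after decreasing $s_1$ the condition $|\xi|\le1$ is preserved. The parameters converge to some $\xi$, and the products of the rotations converge to some $O$ close to $\mathrm{Id}$. At the radius $s=\lambda^js_1$, the distances to these limits are $O(s^{K-\kappa_i})$ and $O(s^K)$. By the decomposition \eqref{change},
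\begin{equation}\label{allscales}
d(u\circ O,\xi,s)\le Cs^K\quad\text{for all }s\le s_1/2.
\end{equation}

{\bf 2.} Let $u$ be as in the theorem and $x_0\in\Sigma^*$. By Proposition \ref{comp} and the definition of $\Sigma^*$, after a rotation there is $\rho>0$ with $u_{x_0,\rho}\in\SL(B_2)$ and $d(u_{x_0,\rho},0,s_1)<s_1^K$. Step 1 then applies to $u_{x,\rho}$ for all $x$ near $x_0$ with $\Theta(u,x)\ge\Theta_0$. In the original coordinates, we obtain an analytic $(n-3)$-manifold $\Gamma_x\ni x$ and a function $v_x$ such that, for small $s$ and near $x$,
\begin{equation}\label{exp}
\fint_{B_s(x)}|u-v_x|^2\le Cs^{2K},\qquad\Big|v_x-\log\frac2{\dist(\cdot,\Gamma_x)^2}\Big|\le C\dist(\cdot,\Gamma_x).
\end{equation}
The constants, and the bounds on the derivatives of $\Gamma_x$, are uniform in $x$. By \eqref{model} and $U\in H^1_{loc}$, the estimate in (ii) holds with $T_x\Gamma_x$ in place of $T_x\M$. Thus the tangent at $x$ is unique, and $T_x\Gamma_x$ does not depend on $K$. It also follows that near $x_0$ the set $\Sigma^*$ coincides with the closed set $\{\Theta\ge\Theta_0\}$.

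Choose a ball $B$ centered at $x_0$, so small that $E=\Sigma^*\cap\overline{2B}$ is compact and the planes $T_x\Gamma_x$, $x\in E$, are close to the $z$-plane. The argument above applies around every point of $E$. By a finite covering, for \emph{every} $K$ the expansions \eqref{exp} hold uniformly on $E$. Near $x$, write $\Gamma_x$ as a graph $y=q_x^K(z)$.

{\bf 3.} Let $k\ge1$ and $K,K'\ge nk/2$. Let $x=(y,z)$ and $x'=(y',z')$ be points of $E$ with $8|x-x'|\le s$, where $s$ is small. We use the expansion of order $K$ at $x$ and that of order $K'$ at $x'$. Suppose that a point of $\Gamma_x\cap B_{s/2}(x)$ has distance $\varrho$ from $\Gamma_{x'}$. On the ball of radius $\varrho/10$ around it, $v_x-v_{x'}\ge2\log9-Cs\ge1$. By \eqref{exp}, $\varrho^n\le Cs^{n+nk}$. Hence $|q_x^K-q_{x'}^{K'}|\le Cs^{k+1}$ on $B_{s/4}(z)$. The derivatives of order $k+1$ are bounded, so by interpolation
\begin{equation}\label{whit}
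|\nabla^j(q_x^K-q_{x'}^{K'})|\le Cs^{k+1-j}\quad\text{on }B_{s/4}(z),\qquad0\le j\le k.
\end{equation}
Taking $x=x'$ and $s\to0$, we see that the $k$-jet of $q_x^K$ at $z$ is independent of $K\ge nk/2$. This defines a jet of infinite order at each point. Now take $s=8|x-x'|$. The case $k=1$ shows that $|x-x'|\le2|z-z'|$ on $E$, after shrinking $B$. For general $k$, \eqref{whit} is then Whitney's compatibility condition on the projection of $E$. By \cite{Whitney} there is a $C^\infty$ function with these jets. Its graph $\M$ contains $E$, and (ii) follows.

{\bf 4.} Let $x$ be as in (iii), and let $x'\in E$ be a nearest point of $\Sigma^*$. Put $s=|x-x'|$ and $\varrho=\dist(x,\M)\in(s^k,s]$. For $K$ large in terms of $n$ and $k$, the manifolds $\M$ and $\Gamma_{x'}$ agree to order $2k$ at $x'$. Hence $\dist(x,\Gamma_{x'})=\varrho+O(\varrho^2)$. By \eqref{allscales}, Lemma \ref{interior} applies at $x$ with $a^2\le C(s/\varrho)^ns^{2K}\le\varrho^2$. So $x$ is regular and $|u(x)-v_{x'}(x)|\le C\varrho$. Together with \eqref{exp}, this proves (iii). \hfill$\square$

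\medskip
\noindent{\bf Proof of Corollaries \ref{cor3} and \ref{corseq}.} If $n=3$, then $\Sigma=\Sigma^*$, $\Phi_\xi=\mathrm{id}$ and $h_\xi=O(r^{\gamma_2})$. By \eqref{allscales} and Lemma \ref{interior}, $u$ is smooth in a punctured neighborhood of each singular point, and $|\phi|\le Cr^K$ there. This is Corollary \ref{cor3}. Corollary \ref{corseq} follows from Proposition \ref{comp} and Theorem \ref{main}, since $u$ is smooth wherever the $u_k$ are locally uniformly bounded above. \hfill$\square$

\section{Two rigidity lemmas}\label{sec5}

The first lemma relies only on Section \ref{sec2}. Its first part is a balancing argument of the kind used for harmonic maps in \cite{BCL}.

\begin{lem}\label{rigid}
Let $u\in\SL(\R^3)$. Suppose that $u$ is homogeneous, or that the mean of $(u-U)^2$ on $\{\rho<r<2\rho\}$ is $o(\rho^{-2})$ as $\rho\to\infty$. Then $u=U$.
\end{lem}

\begin{proof}
{\bf 1.} If $u$ is homogeneous, then $u=U+w(\theta)$, and $w$ is smooth because $\mathcal H^1(\Sigma)=0$. The equation $-\Delta_{S^2}w+2=2e^w$ says that $e^wg_{S^2}$ has curvature $1$. After a rotation, $e^w=(\cosh\tau-\theta_3\sinh\tau)^{-2}$ with $\tau\ge0$. The equation also gives $\int\nabla w\cdot\nabla\theta_3=2\int e^w\theta_3$. Hence, by stationarity,
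\[
0=\int_{S^2}S(u)\theta\cdot e_3=-\int_{S^2}\theta_3\Big(2e^w+\frac12|\nabla w|^2\Big)=-2\int_{S^2}\theta_3e^w\big(1+(1-\theta_3^2)\sinh^2\tau\big).
\]
The last integral is positive if $\tau>0$. So $w=0$.

{\bf 2.} In the second case let $\phi=u-U$. By Proposition \ref{comp}, $u_{0,\rho}\to U$ as $\rho\to\infty$, so $\E(x,\rho)\to\Theta_0$ for every $x$. Elliptic estimates give $|\phi|+r|\nabla\phi|=o(1/r)$. If $x$ is a singular point, then $\Theta(u,x)=\Theta_0$ by Step 1. By \eqref{mono} and Step 1, $u=U(\cdot-x)$, and the decay forces $x=0$.

It remains to exclude that $u$ is smooth, for which we use moving planes \cite{GNN}. Let $y_1>\lambda\ge\lambda_0>0$, and let $y^\lambda$ be the reflection of $y$ in $\{y_1=\lambda\}$. We have $u(y^\lambda)>u(y)$ once $|y|$ exceeds a constant depending on $\lambda_0$. This is clear if $|y^\lambda|\le|y|/2$. Otherwise it follows from
\[
U(y^\lambda)-U(y)\ge\frac{4\lambda(y_1-\lambda)}{|y|^2},\qquad|\phi(y^\lambda)-\phi(y)|=o(|y|^{-2})(y_1-\lambda).
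\]
So the set of $\lambda>0$ for which $u(y^\lambda)\ge u(y)$ throughout $\{y_1>\lambda\}$ contains all large $\lambda$. It is closed, and it is open by the strong maximum principle and Hopf's lemma. It is therefore $(0,\infty)$. As the direction is arbitrary, $u$ is radial. In the variable $\log r$ we get $\phi''+\phi'+2(e^\phi-1)=0$. The exponents at $\phi=0$ have real part $-\frac12$, so a solution which is $o(1/r)$ vanishes identically. This contradicts smoothness.
\end{proof}

\begin{lem}\label{linear}
Let $L\psi=0$ in $B_2\setminus\{r=0\}$, with $\psi,\nabla_z\psi,r\nabla\psi\in L^2(B_2)$. Assume \eqref{lim1} and \eqref{lim2}. Then $\psi$ is an orthogonal sum in $L^2(B_1)$ of regular fields of nonnegative degrees.
\end{lem}

\begin{proof}
Write $\psi=\psi^0+\psi^1+\psi^2$, according to the harmonics $\ell=0$, $\ell=1$ and $\ell\ge2$ in $\theta$. The forms $I$, $R$ and $\B$ are invariant under rotations of $y$, so they split accordingly.

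{\bf 1.} We have $\psi^1=\frac3{4\pi r}G\cdot\theta$, where $G\in L^2(dr\,dz)$. By \eqref{lim2}, $\iint G\Delta\zeta=0$ for the test functions allowed there. They approximate in $H^2(dr\,dz)$ every test function which is even in $r$. So the even extension of $G$ is harmonic in $(r,z)$, and its expansion in harmonic polynomials writes $\psi^1$ as an orthogonal sum of regular fields.

Let $\zeta$ be a radial cutoff and $\chi=\min\{1,r/\rho\}$. Since $\psi,r\nabla\psi\in L^2$, we may test the equation with $\chi^2\zeta^2\psi^2$ (the last superscript labels the component). The function $b=\chi\zeta\psi^2$ satisfies $6\int|b|^2/r^2\le\int|\nabla b|^2$, and $|\nabla\chi|\le\chi/r$. We obtain
\[
\frac13\int|\nabla b|^2\le\int\Big(|\nabla b|^2-\frac{4|b|^2}{r^2}\Big)\le2\int|\psi^2\nabla\zeta|^2 .
\]
Letting $\rho\to0$ shows that $\psi^2\in H^1_{loc}$. On the harmonics $\ell\ge2$ the operator $-L$ is coercive. Thus $\psi^2$ is determined by its trace on a sphere, and is given by separation of variables. The traces of the regular fields form a complete system of eigenfunctions. Indeed, for fixed $Y_\ell$, the polynomial $P(r^2,z)$ is determined by the arbitrary homogeneous polynomial $P(0,z)$. Traces of different degrees have different eigenvalues. Counting dimensions, the functions $P(1-|z|^2,z)$ therefore span all polynomials in $z$.

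So $\tilde\psi=\psi^1+\psi^2$ is a sum of regular fields, orthogonal on each sphere. The degree $-1$ is absent, because the left side of \eqref{lim1} is finite. Computing term by term,
\begin{equation}\label{equal}
\int_0^\rho R(\tilde\psi_\tau)\frac{d\tau}\tau=\frac\rho4\,\partial_\rho I(\tilde\psi_\rho).
\end{equation}
It remains to show that $\psi^0=0$.

{\bf 2.} For a solution $w$ of $Lw=0$ with the same integrability as $\psi$, define the flux
\[
\F(w)=\frac12\int\varpi\,w\,x\cdot\nabla w-\B(w),\qquad\text{so that}\quad\F(w_\rho)=\frac\rho4\,\partial_\rho I(w_\rho)-\B(w_\rho).
\]
Multiply the equation by $\eta\chi\,(y\cdot\nabla w+\frac12w)$, where now $\chi(r)$ increases linearly from $0$ to $1$ on $[\rho,2\rho]$ and is constant on either side. Integration by parts gives
\begin{equation}\label{flux}
\int_{\{\rho<r<2\rho\}}\eta\,\frac r\rho\,q(w)=\F(w)+O\Big(\int_{B_1\cap\{r<2\rho\}}w^2+r^2|\nabla w|^2+|\nabla_zw|^2\Big),
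\end{equation}
where
\[
q(w)=\frac12(\partial_rw)^2+\frac{w\,\partial_rw}{2r}+\frac{w^2}{r^2}-\frac{|\nabla_\theta w|^2}{2r^2}.
\]
For $w=\psi^2$ the function $q(w)$ is integrable. For $w=\psi^1$ its mean over $S^2$ is a multiple of $r^{-1}\partial_rG\cdot\partial_r(G/r)=O(r^{-2})$, since $G$ is even. Letting $\rho\to0$, we find that $\F$ vanishes on all dilations of $\tilde\psi$ by factors at most $1$. By \eqref{equal}, $\tilde\psi$ satisfies \eqref{lim1} with equality. Hence $\psi^0$ satisfies \eqref{lim1}. If $w$ is independent of $\theta$, then
\begin{equation}\label{pos}
q(w)\ge c\big((\partial_rw)^2+w^2/r^2\big),\qquad\text{and so}\quad\F(w)\ge0 .
\end{equation}

{\bf 3.} Suppose that $\psi^0\not\equiv0$. We use a frequency function of Almgren type. Regard $I$, $R$ and $\F$, evaluated on $\psi^0(e^\tau\cdot)$, as functions of $\tau\le0$. By analyticity $I>0$. Put
\[
N=\frac1I\int_{-\infty}^\tau R,\qquad\alpha=\frac{I'}{2I}.
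\]
Inequality \eqref{lim1} says that $\alpha-2N\ge2\F/I\ge0$. Therefore
\[
N'=\Big(\frac RI-\alpha^2\Big)+\alpha(\alpha-2N)\ge\Big(\frac RI-\alpha^2\Big)+(\alpha-2N)^2 .
\]
The first bracket equals $I(x\cdot\nabla w-\alpha w)/I(w)\ge0$, with $w=\psi^0(e^\tau\cdot)$. So $2N$ has a limit $\kappa\ge0$ at $-\infty$, and both terms on the right are integrable. Choose $\tau_k\to-\infty$ along which $\alpha-2N\to0$, and set $w_k=\psi^0(e^{\tau_k}\cdot)/\sqrt{I(\tau_k)}$. Then $I(w_k)=1$ and $\F(w_k)\to0$.

We have $\alpha(\tau_k+\cdot)\to\kappa$ in $L^2_{loc}$, so $w_k$ is bounded in $L^2_{loc}(\R^n)$. The same holds for $r\nabla w_k$, by interior estimates, and for $\nabla_zw_k$, because $\B\ge0$ on the dilations of $w_k$. A subsequence converges smoothly off the axis to a solution $w_\infty$. It is homogeneous of degree $\kappa$, since $R/I-\alpha^2$ is integrable. Applying \eqref{flux} and \eqref{pos} to $w_k(2\,\cdot)$ gives
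\[
\int_{B_1\cap\{\rho<r<2\rho\}}(w_k^2+r^2|\nabla w_k|^2)\le C\rho^2.
\]
Thus $w_k$ and $r\nabla w_k$ converge strongly in $L^2(B_1)$. It follows that $I(w_\infty)=1$ and, by lower semicontinuity, $\F(w_\infty)\le0$. By \eqref{flux} and \eqref{pos},
\begin{equation}\label{vanish}
\int_{\{\rho<r<2\rho\}}\eta\Big((\partial_rw_\infty)^2+\frac{w_\infty^2}{r^2}\Big)\to0\quad\text{as }\rho\to0 .
\end{equation}

If $n=3$, then $w_\infty=cr^\kappa$, and $c=0$ by \eqref{roots}. If $n\ge4$, expand $w_\infty$ in spherical harmonics of $z/|z|$ (even and odd parts if $n=4$). Each coefficient has the form $|z|^\kappa H(r/|z|)$. The function $H$ solves a second order linear equation with a regular singular point at $0$ and exponents $-\frac12\pm\frac{\sqrt7}2i$. If $H\not\equiv0$, then $H(t)^2+t^2H'(t)^2\ge c/t$ for small $t$, which contradicts \eqref{vanish}. In all cases $w_\infty=0$, contrary to $I(w_\infty)=1$.
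\end{proof}

\end{document}
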